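\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\wSL}{\widetilde{\mathrm{SL}}_2(\R)}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Real representations of concordances]{Real representations of concordances and orderability of branched covers}
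\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mod $2$ instanton count of flat $\SU(2)$ connections on a homology cobordism or a concordance is the degree of an algebraic zero-cycle. When the count is odd, the $\SL_2(\R)$ Galois conjugates of a flat connection therefore extend as real representations. We deduce that left-orderability holds throughout entire concordance classes and homology cobordism classes.
\end{abstract}
\maketitle

\section{Introduction}

The double branched cover $\Sigma(K)$ of a knot $K\subset S^3$ is a standard source of concordance invariants, and Alfieri, Kang and Stipsicz \cite{AKS} showed that one gains information by remembering the covering involution. Their reduced connected Floer homology vanishes on both torus knots and alternating knots, so it does not compare these two families. The fundamental group does. It is never left-orderable for the cover of an alternating knot \cite{BGW}, while $\pi_1\Sigma(T_{p,q})$ is left-orderable when $1/p+1/q<1/2$ \cite{BRW}. The L-space conjecture \cite{BGW} predicts that this property detects exactly the non-L-spaces among irreducible rational homology spheres.

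Orderability is not preserved by homology cobordism: the manifold $\Sigma(T_{3,13})=\Sigma(2,3,13)$ bounds a contractible four-manifold \cite{CH}. In this paper we prove that the orderability of this cover nevertheless survives every concordance of the branch knot. We work in the smooth category. A connected sum of torus knots and their mirrors is \emph{reduced} if no summand occurs together with its mirror.

\begin{thm}\label{thm:cover}
Let $J$ be concordant to a reduced sum of torus knots having a summand $\pm T_{p,q}$ with $1/p+1/q<1/2$. Then $\pi_1\Sigma(J)$ has a nontrivial homomorphism to $\wSL$. If $J$ is prime, then $\pi_1\Sigma(J)$ is left-orderable.
\end{thm}

The condition on $p,q$ is necessary, since otherwise the cover of the sum itself is a sum of spherical manifolds. Earlier obstructions of this kind used Floer homology to rule out concordances to alternating knots \cite{AA,FLZ}. Theorem~\ref{thm:cover} applies to all prime knots with non-orderable cover. The same method handles Dehn surgeries.

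\begin{thm}\label{thm:surgery}
Let $J$ be concordant to the positive torus knot $T_{p,q}$ or, more generally, to a reduced sum of torus knots in which $T_{p,q}$ occurs positively and $pq$ is the largest product that occurs. Then $\pi_1S^3_r(J)$ is left-orderable for all but finitely many rational numbers $r<pq-p-q$.
\end{thm}

The bound $pq-p-q$ is optimal already for $J=T_{p,q}$.

There is a parallel result for homology cobordism. Call $a_1\cdots a_n$ the \emph{order} of the Seifert homology sphere $\Sigma(a_1,\dots,a_n)$, and let $R$ be the invariant of Fintushel and Stern \cite{FS85}.

\begin{thm}\label{thm:cobordism}
Let $Y$ be a connected sum of Seifert homology spheres. Suppose that the summands of largest order are all copies of one oriented Brieskorn sphere $\pm\Sigma(a_1,a_2,a_3)$, which has $R=1$ and is not the Poincar\'e sphere. If $Y'$ is homology cobordant to $Y$, then $\pi_1Y'$ has a nontrivial homomorphism to $\wSL$. If $Y'$ is prime, then $\pi_1Y'$ is left-orderable.
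\end{thm}

For example, the spheres $\Sigma(2,3,6n-1)$ with $n\geq2$ have $R=1$ and span a subgroup $\Z^\infty$ of the homology cobordism group \cite{FS90,Fur}. Every prime representative of every nonzero element of this subgroup has left-orderable fundamental group.

All three results come from an arithmetic property of instanton cobordism maps. Let $W$ be a homology cobordism from $Y_0$ to $Y_1$, and let $\alpha,\beta$ be irreducible nondegenerate flat $\SU(2)$ connections on its ends. Let $n(\alpha,\beta)\in\Z/2$ be the matrix entry of the cobordism map that counts instantons of energy zero.

\begin{thm}\label{thm:odd}
Let $k\subset\R$ be a number field containing the traces of $\alpha$ and $\beta$, and let $Q$ be the quaternion algebra spanned over $k$ by the image of $\alpha$. If $n(\alpha,\beta)$ is odd, then $\alpha$ extends to a homomorphism from $\pi_1W$ to the norm one group of $Q\otimes_kk'$, for some extension $k'/k$ of odd degree. In particular, every $\SL_2(\R)$ representation obtained from $\alpha$ by a real embedding of $k$ extends to a representation $\pi_1W\to\SL_2(\R)$.
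\end{thm}

It is known that certain $\SU(2)$ representations must extend. Gordon \cite{Gor} proved this for ribbon concordances using \cite{GR}. For cobordisms with $3$-handles it follows from the Chern--Simons filtration \cite{Dae,NST}, and for concordances from a torus knot it is due to Daemi--Scaduto \cite{DS} and Imori \cite{Imo}. Mares, Nozaki and Taniguchi \cite{MNT} combined such an extension with Galois conjugation to transport hyperbolic volume across a homology cobordism. That idea is one of our starting points. Their argument uses the Nullstellensatz and produces representations into $\SL_2(\C)$, which give no ordering. What is new here is the parity of the degree, which keeps real representations real. The way we use the identity $\|F^+\|=\|F^-\|$ is inspired by the isotropic sections of Borisov--Joyce and Oh--Thomas \cite{BJ,OT}. The passage from real representations to orderings follows Hu \cite{Hu} and Culler--Dunfield \cite{CD}.

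The paper is organized as follows. In Section~\ref{sec:def} we define the count and the zero-cycle. Section~\ref{sec:vanishing} contains a vanishing result for the index bundle, which we use in Section~\ref{sec:algebraic} to prove Theorem~\ref{thm:odd}. Brieskorn spheres are treated in Section~\ref{sec:brieskorn} and torus knots in Section~\ref{sec:torus}. In Section~\ref{sec:order} we derive Theorems~\ref{thm:cover} and~\ref{thm:surgery}.

\section{Definition of the flat count}\label{sec:def}

We treat two situations together.
\begin{itemize}
\item[(a)] $W$ has the integral homology of a punctured $4$-sphere, its boundary components $Y_0,\dots,Y_l$ $(l\geq1)$ are homology spheres, and $C=\emptyset$.
\item[(b)] $W=S^3\times[0,1]$, with ends $Y_0,Y_1$, and $C\subset W$ is a concordance. We fix an odd prime $\nu$ and $\theta\in\frac1\nu\Z\cap(0,\frac12)$, and give $W$ cone angle $2\pi/\nu$ along $C$. Connections are singular along $C$, with meridional holonomy of trace $2\cos\pi\theta$. The $\SU(2)$ bundle splits along $C$, and the adjoint connection is an orbifold connection.
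\end{itemize}
Put $\Pi_i=\pi_1(Y_i\setminus C)$, and let $\Pi$ be the quotient of $\pi_1(W\setminus C)$ by the normal closure of $\Pi_2,\dots,\Pi_l$.

We use the standard compactness, transversality and gluing theorems for instantons on manifolds and orbifolds with cylindrical ends \cite{Don,FS85,Imo,KM93,KM11}. The \emph{energy} of a connection is $\frac1{8\pi^2}\int\tr(F\wedge F)$, and its \emph{index} is the formal dimension of the moduli space. Both are additive, except that gluing along a flat connection with stabilizer $\Gamma$ adds $\dim\Gamma$ to the index. When counting solutions we use small generic holonomy perturbations that vanish near the nondegenerate flat connections, and statements about energy are understood up to the resulting small error. A \emph{trajectory} is a nonconstant solution on a cylinder. A flat connection $\gamma$ is \emph{nondegenerate} if the (orbifold) group $H^1(\ad\gamma)$ vanishes.

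Let $\alpha,\beta$ be irreducible and nondegenerate on $Y_0,Y_1$. Let $\B$ be the Hilbert manifold of gauge classes of connections of energy zero on $W$, with limits $\alpha$ at $Y_0$, $\beta$ at $Y_1$, and the trivial connection at the other ends. We use $L^2_4$ norms with a small exponential weight. The self-dual curvature is a Fredholm section $F^+$ of a Hilbert bundle $\mathcal E\to\B$. Since the energy is zero,
\begin{equation}\label{eq:energy}
\|F_A^+\|_{L^2}=\|F_A^-\|_{L^2}\qquad\text{for all }[A]\in\B .
\end{equation}
So the zero set $M$ of $F^+$ is the compact space of flat connections. The index is constant on $M$, because it is determined by the limits and by curvature integrals over $W$ and $C$. If it is zero, let $n(\alpha,\beta)\in\Z/2$ be the number of zeros of a small perturbation of $F^+$. Otherwise put $n(\alpha,\beta)=0$.

Next we describe $M$ algebraically. Let $k\subset\R$ be a field and $Q$ a quaternion algebra over $k$ whose norm one group $\G$ has $\G(\R)=\SU(2)$. Assume that $\alpha$ takes values in $\G(k)$. Let $\Orb\subset\operatorname{Hom}(\Pi_1,\G)$ be a smooth three-dimensional $k$-subvariety whose real points form the conjugacy class of $\beta$. Choose a path from $Y_0$ to $Y_1$, and present $\Pi$ by adjoining generators $x_1,\dots,x_n$ and relators $r_1,r_2,\dots$ to $\Pi_0*\Pi_1$. Using $\alpha$ on $\Pi_0$, we regard the relators as maps on
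\[
\A=\Orb\times\G^n,\qquad d=\dim\A .
\]
Let $V\subset\A$ be the subscheme defined by the equations $r_j=1$. Its points are extensions of $\alpha$ to $\Pi$. After adding a generator that is also a relator, $V$ is nowhere dense. Holonomy along the chosen path and loops defines a submersion $h\colon\B\to\A(\R)$ which identifies $M$ with $V(\R)$.

By resolution of singularities there is a projective birational map $b\colon\A'\to\A$ of smooth $k$-varieties, an isomorphism away from $V$, such that $b^{-1}(V)=\sum m_iD_i$ with the $D_i$ smooth divisors crossing normally. Let $\mathcal L$ be the line bundle of this divisor. On each $D_i$ choose a zero-cycle $z_i$ representing the part of degree $d-1$ of $c(b^*T\A)\,c(\mathcal L)^{-1}$, and put $z=\sum m_iz_i$.

\begin{thm}\label{thm:cycle}
If $n(\alpha,\beta)$ is odd, then $z$ has odd degree over $k$, for any of the above choices. In particular, $V$ has a point over an extension of $k$ of odd degree.
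\end{thm}

\section{A vanishing result}\label{sec:vanishing}

Linearizing $F^+$ along $M$ gives an index bundle in $KO(M)$.

\begin{prop}\label{prop:vanishing}
The total Stiefel--Whitney class of the index bundle is $1$.
\end{prop}

\begin{proof}
Let $Z$ be a component of $M$, with a base point. It is a finite complex. Gauge transformations that tend to $1$ at $Y_0$ act freely, so there is a universal $\SU(2)$ bundle $\E\to Z\times W$. It splits as $\xi\oplus\xi^{-1}$ over $Z\times C$. We compare this family with the constant family at the base point, whose bundle and splitting are trivial.

The two families are identified over $Y_0$. Over $Y_i$ with $i\geq2$ we identify them by parallel transport along a path from $Y_0$. Over $Y_1$ there is an isomorphism $\iota_y$ of flat bundles for each $y\in Z$, unique up to sign. The sign does not affect the adjoint bundles, so we obtain relative classes
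\[
f=[\ad\E\otimes\C]-3\in K\bigl(Z\times(W,\partial W)\bigr),\qquad
f_C=[\xi^{-2}]-1\in K\bigl(Z\times(C,\partial C)\bigr).
\]

\emph{Step 1: a complex index.} The bundle $\Lambda^+$ of $W$ is trivial, and any map $C\to S^2$ is null-homotopic. Hence $W$ has an almost complex structure for which a neighborhood of $C$ is a product of $C$ with a disk. The symbol of $d^*+d^+$ is the underlying real symbol of the Dolbeault operator. By excision for families \cite{AS}, the index bundle is stably the underlying real bundle of
\begin{equation}\label{eq:I}
I=\ind_W(f)-\ind_C(f_C)\in\widetilde K(Z),
\end{equation}
where $\ind_W$ and $\ind_C$ are the Dolbeault indices of the smooth manifolds $W$ and $C$.

The second term in \eqref{eq:I} is the orbifold correction, and arises as follows. Near $C$ the complexified adjoint orbifold bundle is $\C\oplus\xi^2(\theta)\oplus\xi^{-2}(-\theta)$, where $(\pm\theta)$ denotes the twist of degree $\pm\theta$ in the normal disk. By excision, the difference between the orbifold and smooth indices can be computed in $C\times S^2$. On a sphere with one cone point, the line bundles of degrees $0,\theta,-\theta$ have $\bar\partial$-indices $1,1,0$, whereas the smooth trivial bundle has index $1$.

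\emph{Step 2: removing the sign.} Choose an arc from $Y_0$ to $Y_1$, lying in $C$ in case (b). Trivialize $\E$ (in case (b), $\xi$) over the product of $Z$ with this arc, starting from the identification at $Y_0$. At the far end of the arc, $\iota_y$ is given by an element $u(y)$ of $\SU(2)/\pm1$ (in case (b), of $\mathrm U(1)/\pm1$). Regard $u(y)$ as a constant automorphism of the trivial bundle over $Y_1$. Then $u(y)^{-1}\iota_y$ is a well-defined isomorphism of $\SU(2)$ bundles.

Using it in place of $\iota_y$ changes $f$ by an element of $K^{-1}(Z)\cdot K^1(W,\partial W)$, and changes $f_C$ similarly. Such elements have index zero, since $K^1(\mathrm{pt})=0$. We may therefore assume that $\E$ and $\xi$ themselves are trivialized over the boundary.

\emph{Step 3: Adams operations.} The group $K^*(W,\partial W)$ is free. It has one even generator $s$, pulled back from $S^4$, and odd generators $s_i$, pulled back from $S^1$. All products of these vanish. Write
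\[
e=[\E]-2=e_0s+\sum e_is_i,\qquad e_0\in K(Z),\quad e_i\in K^{-1}(Z).
\]
Then $e^2=0$. For an $\SU(2)$ bundle we have $\psi^2[\E]=[\E]^2-2$ and $[\ad\E\otimes\C]=[\E]^2-1$. Hence
\[
f=\psi^2e=e^2+4e=4e .
\]
The operation $\psi^2$ respects the decomposition of $e$, and $\psi^2s=4s$. Comparing coefficients of $s$ gives $\psi^2(4e_0)=4e_0$. So $\ind_W(f)=\pm4e_0$ is fixed by $\psi^2$.

On the annulus, $e'=[\xi^{-1}]-1$ satisfies $f_C=\psi^2e'=2e'$, and $\psi^2$ multiplies the even generator by $2$. So $\ind_C(f_C)$ is also fixed by $\psi^2$.

Now $\psi^2x\equiv x^2\pmod 2$, and $\widetilde K(Z)$ is nilpotent. Thus $\psi^2-1$ is invertible on $\widetilde K(Z)\otimes\Z_{(2)}$, and $I$ has odd order. The classes $1+H^{>0}(Z;\Z/2)$ form a $2$-group, so $c(I)\equiv1\pmod2$. This reduction is the Stiefel--Whitney class of the underlying real bundle.
\end{proof}

\section{Odd degree extensions}\label{sec:algebraic}

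Assume that the index is zero. We first reduce $F^+$ to finite dimensions, with $\A(\R)$ as the ambient manifold.

At a point of $M$, the kernel of $dF^+$ consists of closed forms by \eqref{eq:energy}. A closed form that does not change the holonomy is a gauge direction. So $dF^+$ is injective on $\ker dh$, with cokernel of dimension $d$. Choose a rank $d$ subbundle $O\subset\mathcal E$ near $M$ such that $dF^+\colon\ker dh\to\mathcal E/O$ is invertible along $M$.

By the implicit function theorem, for each $g$ in a neighborhood $U$ of $V(\R)$ there is a unique $[A(g)]$ near $M$ with holonomy $g$ and $F^+_{A(g)}\in O$, and it depends smoothly on $g$. Put
\[
\kappa(g)=F^+_{A(g)} .
\]
Then $\kappa$ is a section of $O\to U$ with zero set $V(\R)$, and $n(\alpha,\beta)$ is the mod $2$ Euler number of $O$ relative to $\kappa$. The index bundle is $T\A-O$, so Proposition~\ref{prop:vanishing} gives
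\begin{equation}\label{eq:w}
w(O)=w(T\A)\quad\text{on }V(\R).
\end{equation}

Although $\kappa$ is not algebraic, it vanishes to the same order as the equations of $V$.

\begin{lem}\label{lem:order}
Let $g(t)$ be a smooth arc in $U$ with $g(0)\in V(\R)$, and let $m\geq1$. Then $\kappa(g(t))=O(t^m)$ if and only if $r_j(g(t))=1+O(t^m)$ for all $j$.
\end{lem}

\begin{proof}
Suppose $\kappa(g(t))=O(t^m)$. By \eqref{eq:energy}, the full curvature of $A(g(t))$ is $O(t^m)$ in $L^2$. It is a smooth path in the weighted space $L^2_3$, so its Taylor coefficients below order $m$ vanish. It is therefore $O(t^m)$ in the weighted $C^0$ norm. Each relator bounds a disk in $W\setminus C$, so its holonomy is $1+O(t^m)$.

Conversely, suppose the relators hold modulo $t^m$. Then $g(t)$ defines a homomorphism from $\Pi$ to the Lie group $\G(\R[t]/t^m)$, which is an extension of $\SU(2)$ by a contractible group. Consider the corresponding flat connection. In case (b) its meridional holonomy is independent of $t$, since it is given by $\alpha$. On the ends it is isomorphic to the constant connections $\alpha$, $\beta$ and the trivial one.

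Reduce the structure group to $\SU(2)$, extending the reductions over the ends. This writes the flat connection as
\[
A_t=A_0+ta_1+\dots+t^{m-1}a_{m-1},
\]
with the $a_i$ compactly supported. As a path of $\SU(2)$ connections, $A_t$ has curvature $O(t^m)$ and holonomy $g(t)+O(t^m)$. The implicit function theorem gives $[A(g(t))]=[A_t]+O(t^m)$, and so $\kappa(g(t))=O(t^m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
The map $b$ is proper of degree one mod $2$ on real points. So $n(\alpha,\beta)$ is the Euler number of $b^*O$ relative to $b^*\kappa$.

Let $\sigma$ be the canonical section of $\mathcal L$. Near a real point of $b^{-1}(V)$ it is a monomial in local coordinates. By Lemma~\ref{lem:order}, $b^*\kappa$ and $\sigma$ vanish to the same order along every arc through such a point. Applying this to the coordinate lines shows that $b^*\kappa=\sigma\kappa'$ with $\kappa'$ smooth. Applying it to an arc transverse to all branches of the divisor shows that $\kappa'$ does not vanish.

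Thus $\kappa'$ embeds $\mathcal L$ in $b^*O$, and $b^*\kappa=(\sigma,0)$ in a splitting $b^*O=\mathcal L\oplus O'$. The relative Euler class is the product of $w_{d-1}(O')$ with the class dual to $\sum m_i[D_i(\R)]$. Each $D_i(\R)$ is a compact manifold mapping to $V(\R)$, so \eqref{eq:w} gives
\[
n(\alpha,\beta)=\sum_i m_i\,\bigl\langle w(b^*T\A)\,w(\mathcal L)^{-1},\,[D_i(\R)]\bigr\rangle .
\]

The cycle class map $CH^*(D_i)\to H^*(D_i(\R);\Z/2)$ is a ring homomorphism that takes Chern classes to Stiefel--Whitney classes \cite{BH}. So the right side counts the real points of $z$. A closed point of degree $j$ over $k$ has a number of real points congruent to $j$ mod $2$. Hence $\deg z$ is odd. Some point of $z$ then has odd degree, and it maps to $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Apply Theorem~\ref{thm:cycle}, with $\Orb$ the variety of representations having the character of $\beta$. Every real embedding of $k$ extends to a real embedding of $k'$, because the degree is odd.
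\end{proof}

\section{Brieskorn spheres}\label{sec:brieskorn}

We need the following facts from \cite{FS90}; see also \cite{KK}. On a Seifert homology sphere of order $a$, all Chern--Simons values are multiples of $1/4a$. On $\Sigma=\Sigma(a_1,a_2,a_3)$, oriented as a singularity link, every irreducible flat connection $\gamma$ is nondegenerate. Connections from $\gamma$ to the trivial connection $\Theta$ have odd index. Hence those from $\Theta$ to $\gamma$, and those between irreducibles, have even index. If the generators of the triangle group act in $\ad\gamma$ as rotations by $2\pi l_i/a_i$, then the energy from $\gamma$ to $\Theta$ is
\begin{equation}\label{eq:cs}
\frac{e^2}{4a}\ \bmod\ \tfrac14\Z,\qquad e=a\sum\pm\frac{l_i}{a_i},
\end{equation}
for any choice of signs.

We also use that a compact prime orientable three-manifold has left-orderable fundamental group if this group maps nontrivially to $\wSL$ \cite[Theorem 1.1]{BRW}.

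\begin{proof}[Proof of Theorem~\ref{thm:cobordism}]
Reversing orientations if necessary, let $\Sigma$ be the summand of largest order $a$, and put $E=1/4a$. Let $\delta(\gamma)\in\Z/2$ count trajectories of index one and energy $E$ from $\gamma$ to $\Theta$.

We recall the argument of \cite{FS85,Fur}. The mapping cylinder of the Seifert fibration of $\Sigma$ carries a moduli space of energy $E$ and dimension $R=1$, with trivial limit, exactly one reducible and no bubbling. Its other ends consist of a solution of energy zero followed by a trajectory counted by $\delta$. So $\delta(\alpha)$ is odd for some $\alpha$.

There is a cobordism from the disjoint union of the summands of $Y$ to $Y'$ with the homology of a punctured sphere. Let $W$ be its double along $Y'$, and let $Y_0$ be an incoming copy of $\Sigma$. Consider the moduli space on $W$ of index one and energy $E$, with limit $\alpha$ at $Y_0$ and $\Theta$ at all other ends. There is no bubbling, and there is too little energy for a trajectory on an end of order less than $a$.

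In a broken limit, the solution on $W$ is either irreducible, of index at least $0$, or trivial, of index $-3$. Additivity of the index then leaves exactly one trajectory, of index one. By parity it runs from an irreducible to $\Theta$, and so it has energy $E$. Either it lies on $Y_0$ and is followed by the trivial connection on $W$, or it lies on an outgoing copy of $\Sigma$ and is preceded by a solution of energy zero. Counting ends gives
\[
\delta(\alpha)=\sum n(\alpha,\beta)\,\delta(\beta),
\]
where $\beta$ runs over the irreducibles on the outgoing copies of $\Sigma$. Hence some $n(\alpha,\beta)$ is odd.

The traces of $\alpha$ and $\beta$ are algebraic integers in a totally real number field $k$. Theorem~\ref{thm:cycle} extends $\alpha$ to a representation $\rho$ of $\pi_1W$ in $Q\otimes k'$, with $k'/k$ of odd degree, which is trivial on the other incoming ends. At a real place of $k'$ above the given one, $\rho$ is an $\SU(2)$ representation. Its Chern--Simons invariant on $Y'$ equals that of $\alpha$, which is $\pm E\neq0$ mod $\Z$. So $\rho$ is nontrivial on $\pi_1Y'$.

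The image of $\alpha$ is infinite. Otherwise it would be the binary icosahedral group, and $120E$ would be an integer, whereas $a>30$. The image lies in an order of $Q$, and an order in a totally definite algebra has finitely many elements of norm one. So $Q$ splits at some real place of $k$. This place extends to $k'$, and we obtain a nontrivial representation $\pi_1Y'\to\SL_2(\R)$. It lifts to $\wSL$ since $H^2(Y';\Z)=0$.
\end{proof}

\section{Torus knots}\label{sec:torus}

Throughout this section $J$ and $T=T_{p,q}$ are as in Theorem~\ref{thm:surgery}, and $N=pq$. Then $K_+$ is concordant to $J\#K_-$, where $K_\pm$ are sums of positive torus knots, $T$ is a summand of $K_+$ but not of $K_-$, and all summands have product at most $N$. Let $C$ be this concordance followed by its reverse. It runs from $K_+$ to itself.

\subsection{Representations}
The group of $T$ has center generated by the fiber $\mathsf h$, and its longitude is $\lambda=\mathsf h\mu^{-N}$. Modulo the center it is the free product of cyclic groups of orders $p$ and $q$, with generators $\mathsf a,\mathsf b$ such that $\mu=\mathsf{ab}$. Two quaternions of norm one whose $p$-th and $q$-th powers, respectively, are $\pm1$ therefore determine a representation. It sends $\mathsf a,\mathsf b$ to these quaternions up to sign, and $\mu$ to their product.

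Suppose the two traces are $2\cos(\pi i/p)$ and $2\cos(\pi j/q)$, with $0<i<p$ and $0<j<q$. An irreducible $\SU(2)$ representation with $\tr\mu=2\cos\pi\theta$ exists, and is unique, exactly when
\[
\Bigl|\frac ip-\frac jq\Bigr|<\theta<\min\Bigl(\frac ip+\frac jq,\ 2-\frac ip-\frac jq\Bigr).
\]
The pairs $(i,j)$ and $(p-i,q-j)$ give the same representation. We conclude:

\begin{lem}\label{lem:reps}
Let $1/N<\theta<1/(N-1)$. A torus knot with product less than $N$ has no irreducible $\SU(2)$ representation with $\tr\mu=2\cos\pi\theta$. One with product $N$ has exactly one, and for it $|iq-jp|=1$. \qed
\end{lem}

Fix this pair $(i,j)$ for $T$, and put
\[
x=2\cos\frac{\pi i}p,\qquad y=2\cos\frac{\pi j}q,\qquad k_0=\Q(x,y)=\Q\Bigl(\cos\frac\pi p,\cos\frac\pi q\Bigr).
\]
Let $\mathcal Q$ be the $k_0[u]$-algebra with basis $1,\mathsf a,\mathsf b,\mathsf{ab}$, in which $\mathsf a,\mathsf b$ have norm one and $\mathsf a,\mathsf b,\mathsf{ab}$ have traces $x,y,u$. It is a quaternion algebra wherever
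\[
\Delta=x^2+y^2+u^2-xyu-4
\]
is nonzero. At a real place it is definite if $\Delta<0$ and split if $\Delta>0$. We obtain a representation $\alpha_u$ of the group of $K_+$ in $\mathcal Q$, which is the above one on $T$ and is abelian on the other summands.

\subsection{An odd count}
By Dirichlet's theorem there are arbitrarily large primes $\nu\equiv-1\pmod N$. For such a prime put
\[
\theta=\frac1N+\frac1{N\nu},\qquad E=\frac1{4N\nu^2}.
\]
We are in situation (b). Let $\Theta$ now denote the abelian flat connection on $(S^3,K_+)$. Let $T_1=T,T_2,\dots,T_m$ be the summands of $K_+$ with product $N$. By Lemma~\ref{lem:reps}, for each $s\leq m$ there is a unique flat connection $\alpha_s$ that is non-abelian exactly on $T_s$. Every other irreducible is non-abelian on at least two of the $T_s$.

The $\nu$-fold branched cover of $K_+$ is a connected sum of Brieskorn spheres. The connection $\ad\Theta$ lifts to the trivial connection, and $\ad\alpha_s$ lifts to one that is irreducible on a single summand. By Mayer--Vietoris, $\Theta$ and the $\alpha_s$ are nondegenerate.

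On the cover of each $T_s$, formula \eqref{eq:cs} applies with $e=N\nu\theta-\nu=1$. So if $\gamma$ is non-abelian on $c$ summands, then the energy from $\gamma$ to $\Theta$ is $cE$ modulo $\frac1{4\nu}\Z$. For large $\nu$ this has the following consequence.
\begin{quote}
$(*)$ A trajectory of energy at most $E$ that ends at $\Theta$ starts at some $\alpha_s$. One that starts at $\alpha_s$ ends at $\Theta$. Both have energy exactly $E$. None starts at $\Theta$.
\end{quote}
The same holds for any sum of some of the summands of $K_+$. Let $\delta_s\in\Z/2$ count trajectories of index one and energy $E$ from $\alpha_s$ to $\Theta$.

\begin{lem}\label{lem:delta}
The number $\delta_1$ is odd.
\end{lem}

\begin{proof}
We adapt the Fintushel--Stern argument, working with $\SO(3)$ orbifold bundles. Let $X_T$ be the mapping cylinder of the Seifert fibration of $S^3$ that has $T$ as a regular fiber. This is a weighted blow-up of the $4$-ball. It has cone points of orders $p$ and $q$, and its core sphere $B$ has square $-1/N$. The knot $T$ bounds a fiber disk $D$, with $[D]=-N[B]$. Give $D$ cone angle $2\pi/\nu$.

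The orbifold line bundles on $X_T$ are the powers of a bundle $L$ of degree $1/N\nu$ on $B=S^2(p,q,\nu)$. This is the bundle with first Chern class $[B]$, given the weight $\theta$ along $D$. Thus $c_1(L)=[B]+\theta[D]=-[B]/\nu$, and the reducible instanton on $\R\oplus L$ has energy $-c_1(L)^2/4=E$.

Write $K_+=K'\#T$. The boundary sum of $X_T$ with the product cobordism on $K'$ is a cobordism $X$ from $K'$ to $K_+$. Consider the moduli space on $X$ that contains the above reducible. It has abelian limits at both ends. It contains no other reducible, since $L^n$ has energy $n^2E$.

We claim that its dimension is one. The summand $\R$ contributes $-1$. The summand $L$ contributes $-(\chi_L+\sigma_L)$, where $\chi_L$ and $\sigma_L$ are the complex indices of the twisted de Rham and signature operators. The product part contributes nothing to these, so we compute on $X_T$. It retracts to $B$, and the three isotropy groups of $B$ act nontrivially on $L$. Hence $\chi_L=2-3=-1$.

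To find $\sigma_L$, close up $X_T$ with a $4$-ball containing a pushed-in Seifert surface, so that $D$ closes up to a surface $S$. By the orbifold index theorem \cite{Kaw}, the twisted signature of the closed pair is the ordinary signature, plus $2[B]\cdot([B]+[S])$, plus the contributions of the two isolated cone points. It does not depend on the weight along $S$. By additivity \cite{APS}, the difference $\sigma_L-\sigma_T(e^{2\pi i\theta})$ is then independent of the rational weight $\theta$, where $\sigma_T$ is the Levine--Tristram signature.

At the weight $1/N$ the bundle is flat and nontrivial. Its second cohomology then vanishes, so $\sigma_L=0$. This weight is the first root of the Alexander polynomial of $T$, where $\sigma_T=-1$. At our weight $\sigma_T=-2$, so $\sigma_L=-1$. The dimension is therefore $-1+2=1$.

After perturbation, the reducible is a boundary point of this one-dimensional moduli space. A bubble has energy at least $1/\nu>E$, so none occurs. By $(*)$, every other end consists of a solution of energy zero on $X$ followed by a trajectory from some $\alpha_s$ to $\Theta$. A flat connection on $X$ with abelian incoming limit is abelian on $K'$, so $s=1$. Thus the number of these ends is a multiple of $\delta_1$, and it must be odd.
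\end{proof}

\begin{lem}\label{lem:count}
On the concordance $C$, the count $n(\alpha_1,\alpha_s)$ is odd for some $s$.
\end{lem}

\begin{proof}
Consider the moduli space of index one and energy $E$ from $\alpha_1$ to $\Theta$. The only reducible solution on $(W,C)$ is the abelian flat connection. It is regular, of index $-1$, because the $\nu$-fold branched cover of $C$ is a rational homology cobordism.

By $(*)$ and additivity of the index, the ends are of two kinds. One is a trajectory from $\alpha_1$ to $\Theta$ followed by the abelian connection. The other is a solution of index and energy zero followed by a trajectory from some $\alpha_s$ to $\Theta$. Hence $\delta_1=\sum_sn(\alpha_1,\alpha_s)\,\delta_s$, and Lemma~\ref{lem:delta} applies.
\end{proof}

\subsection{A curve of representations}
We now let $\nu$ vary.

\begin{prop}\label{prop:curve}
There is an extension $F/k_0(u)$ of odd degree such that $\alpha_u$ extends to a homomorphism $\rho$ from $\pi_1(W\setminus C)$ to the norm one group of $\mathcal Q\otimes F$. The restriction of $\rho$ to each summand of $K_-$ is abelian, and its restriction to $J$ is non-abelian.
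\end{prop}

\begin{proof}
Fix an $s$ that works in Lemma~\ref{lem:count} for infinitely many $\nu$. Over $k_0(u)$, let $\Orb$ be the reduced variety of representations of the outgoing knot group that have $\tr\mu=u$ and are non-abelian exactly on $T_s$. It is a finite union of conjugacy classes. Using $\alpha_u$, construct $\A$, $V$, $b$ and $z$ over $k_0(u)$ as in Section~\ref{sec:def}.

These data spread out over an open subset of the $u$-line. After we shrink it, the varieties and divisors are smooth over it, the crossings are relatively normal, and the cycles $z_i$ are finite and flat. For large $\nu$, the fiber at $u=2\cos\pi\theta$ is then a valid choice of data for the pair $(\alpha_1,\alpha_s)$ over $k=k_0(2\cos\pi\theta)$. Indeed, the real points of $\Orb$ in this fiber form the class of $\alpha_s$, by Lemma~\ref{lem:reps}. Specialization preserves the degree of $z$, so this degree is odd by Theorem~\ref{thm:cycle}. This gives $F$ and $\rho$.

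Suppose that $\rho$ is non-abelian on a summand $T_{p',q'}$ of $K_-$. Embed $k_0(u)$ in $\R$ by sending $u$ to a transcendental number $2\cos\pi\theta'$ with $1/N<\theta'<1/(N-1)$, and extend the embedding to $F$. Then $\rho$ becomes an $\SU(2)$ representation. By Lemma~\ref{lem:reps}, $p'q'=N$, and the traces of $\rho$ generate a field containing $\cos(\pi/p')$ and $\cos(\pi/q')$. So these two numbers generate an extension of $k_0$ of odd degree inside $\Q(e^{\pi i/N})$.

Choose $w$ with $w\equiv1\pmod{2p}$ and $w\equiv-1\pmod{2q}$. It defines an involution of $\Q(e^{\pi i/N})$ fixing $k_0$, and this involution must fix the odd degree extension too. Thus $w\equiv\pm1$ modulo each of $2p'$ and $2q'$. If $w\equiv1\pmod{2p'}$, then $2\gcd(p',q)$ divides both $w-1$ and $w+1$, so $p'$ divides $p$. If $w\equiv-1\pmod{2p'}$, then likewise $p'$ divides $q$. The same holds for $q'$. Hence $\{p',q'\}=\{p,q\}$, contrary to the fact that $T$ is not a summand of $K_-$.

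So $\rho$ kills the longitude of $K_-$. It follows that
\[
\rho(\lambda_J)=\rho(\lambda_T)=\pm\rho(\mu)^{-N}\neq1,
\]
and $\rho$ is non-abelian on $J$.
\end{proof}

\section{Some orderability results}\label{sec:order}

We use the following consequence of the Chinese remainder theorem. For any $i'$ prime to $p$ and $j'$ prime to $q$, some real embedding of $k_0$ takes $(x,y)$ to
\[
\bigl(\pm2\cos(\pi i'/p),\ \pm2\cos(\pi j'/q)\bigr).
\]
Let $\sigma_0$ be such an embedding for $i'=j'=1$.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Move all summands $\pm T_{2,n}$ to the other side, replacing $J$ by a knot $J'$. Among the remaining torus knots only $T_{3,4}$ and $T_{3,5}$ fail the inequality $1/p+1/q<1/2$, and they have the two smallest products. So a summand $T_{p,q}$ with maximal product satisfies the inequality. After taking mirrors we may assume that it occurs positively. Apply Proposition~\ref{prop:curve} to $J'$. We shall specialize $\rho$ at $u=0$.

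Let $\mathcal Q_0$ be the algebra at $u=0$, so that $\Delta=x^2+y^2-4$. At $\sigma_0$ we have $\Delta>0$, because $\pi/p+\pi/q<\pi/2$. So $\mathcal Q_0$ splits there.

It is definite at another place. Take $i'$ prime to $p$ and closest to $p/2$. Then $\cos^2(\pi i'/p)\leq1/4$ for odd $p$, with equality only for $p=3$. For even $p\geq4$ it is at most $3/4$, with equality only for $p=6$. Choose $j'$ in the same way. Since $p$ and $q$ are coprime, $\Delta<0$ at the resulting place.

As $F/k_0(u)$ has odd degree, it has a place $v$ above $u=0$ whose residue field $k'$ has odd degree over $k_0$. Both real places above extend to $k'$. In particular, the norm form of $\mathcal Q_0\otimes k'$ is anisotropic. Hence every element of norm one in $\mathcal Q\otimes F$ has $v$-integral coordinates. We may therefore reduce $\rho$ modulo $v$, obtaining a representation $\bar\rho$ in $\mathcal Q_0\otimes k'$ with traceless meridians.

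We claim that $\bar\rho$ is non-abelian on $J'$. Suppose not, and work over the power series ring $\overline\Q[[t]]$ containing the valuation ring of $v$. We can conjugate $\rho(\mu)$ to be diagonal, and then $\bar\rho$ is diagonal on $J'$. Since $\rho$ is non-abelian on $J'$, some off-diagonal entry is nonzero. The terms of lowest order in that entry form a nonzero cocycle that vanishes on $\mu$, with coefficients in the character $\mu\mapsto-1$. The cohomology with these coefficients is zero, as $\Delta_{J'}(-1)\neq0$. A coboundary that vanishes on $\mu$ is zero, so this is a contradiction.

At a place of $k'$ above $\sigma_0$ we get a non-abelian representation of the group of $J'$ in $\SL_2(\R)$ with traceless meridians. On a summand $\pm T_{2,n}$ its projectivization factors through a finite dihedral group. Finite subgroups of $\PSL_2(\R)$ are cyclic, so the representation is abelian on these summands. It is therefore non-abelian on $J$.

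Finally, we argue as in \cite{Hu}. Lift the representation of the group of $J$ to $\tilde\rho$ with values in $\wSL$. Then $\tilde\rho(\mu)^2=\zeta$ is central. On the subgroup of loops with even linking number, the homomorphism
\[
\gamma\longmapsto\tilde\rho(\gamma)\,\zeta^{-\operatorname{lk}(\gamma,J)/2}
\]
kills $\mu^2$, and so it descends to $\pi_1\Sigma(J)$. It is nontrivial because $\tilde\rho$ is non-abelian. If $J$ is prime then $\Sigma(J)$ is prime, and its group is left-orderable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Consider the representations of the group of $T$ in $\PSL_2(\R)$ that send $\mathsf a$ and $\mathsf b$ to rotations of the hyperbolic plane by $2\pi/p$ and $2\pi/q$ about distinct points. Lift the rotations to $\wSL$ with translation numbers $1/p$ and $1/q$. As the centers move apart, the product of the lifts is elliptic, and its translation number $t$ runs through the interval $(1/p+1/q,\,1)$. Lift the representation so that $\mu$ maps to this product.

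The image of $\mathsf h$ is central, hence independent of $t$. The image of $\lambda$ tends to $1$ as the centers merge. So $\lambda$ has translation number $p+q-Nt$. Twisting the lift by the center changes the translation number of $\mu$ to $t+n$, for any $n\in\Z$, and does not change that of $\lambda$.

These representations are the projectivizations of $\alpha_u$ at the place $\sigma_0$, for $u=\pm2\cos\pi t$. The curve with function field $F$ has odd degree over the $u$-line, so it has a real point above each such $u$. At all but finitely many of these points $\rho$ has no pole. So for all but finitely many $t$ the representation extends to $\pi_1(W\setminus C)\to\PSL_2(\R)$. The extension is abelian on $K_-$ and on the summands of the incoming copy of $K_+$ other than $T$.

Since $H^2(W\setminus C;\Z)=0$, the extension lifts to $\wSL$, and we can choose the lift to realize any $n$. The meridian and longitude of $J$ then have the same images as those of $T$, up to simultaneous conjugation. They lie in an elliptic one-parameter subgroup, on which the translation number is injective. The lift therefore descends to a nontrivial homomorphism on $\pi_1S^3_r(J)$ whenever
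\[
r=\frac{Nt-p-q}{t+n}
\]
is rational. For $n=0$ this function of $t$ is a bijection onto $(0,\,pq-p-q)$, and for $n=-1$ it is a bijection onto $(-\infty,0)$. So we obtain all but finitely many rational $r<pq-p-q$. Only finitely many surgeries on $J$ are reducible \cite{GL}, and all the remaining ones in this set have left-orderable fundamental group.
\end{proof}

\end{document}
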